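\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{MSC}{Minimal Syzygy Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}
\title{The linear strand of a general curve in projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The maximal rank theorem for quadrics gives the first Betti number in the linear strand of a general curve of degree $d$ in $\PP^r$. We bound the whole strand, proving that $K_{p,1}=0$ for all $p\geq r/\lfloor d/r\rfloor$. When $r$ divides $d$, as it does when the Brill--Noether number is zero, this determines the length of the strand to within one, and exactly for infinitely many $r$ in every speciality. For canonical curves the statement is the generic case of Green's conjecture.
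\end{abstract}

\maketitle

\section{Introduction}

Let $X\subset\PP^r$ be a smooth complex curve of genus $g$ and degree $d$, embedded by the complete linear series $V=H^0(X,L)$. The Koszul cohomology group $K_{p,j}(X,L)$ is the middle homology of
\[
\wedge^{p+1}V\otimes H^0(L^{j-1})\to\wedge^pV\otimes H^0(L^j)\to\wedge^{p-1}V\otimes H^0(L^{j+1}),
\]
and we write $\kappa_{p,j}$ for its dimension. The groups $K_{p,1}$ form the \emph{linear strand} of $X$: the quadrics containing $X$, the linear syzygies among them, and so on. In particular, $K_{1,1}$ and $K_{0,2}$ are the kernel and cokernel of $\mu_2\colon\Sym^2V\to H^0(L^2)$.

Put $s=g-d+r$ and $\rho=g-(r+1)s$, so that $d=(s+1)r+\rho$. We always assume that $r\geq3$, $s\geq0$, and $\rho\geq0$. For a general linear series on a general curve, Jensen and Payne proved by tropical methods that $\mu_2$ has maximal rank \cite[Theorem~1.1]{JP}; see also \cite{Ballico}. In other words, one of $\kappa_{1,1}$ and $\kappa_{0,2}$ is zero. The same question arises on every diagonal of the Betti table, since for $1\leq p\leq r$ the difference $\kappa_{p,1}-\kappa_{p-1,2}$ equals
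\begin{equation}\label{eq:chi}
\chi_p=p\binom rp\left(\frac{r+1}{p+1}+\frac{s}{r+1-p}-\frac dr\right).
\end{equation}
When $\rho=0$, the expected answer is the following; see \cite{Farkas09} and \cite[\S5]{AF}.

\begin{MSC}
Suppose $\rho=0$ and $X$ is general. Then
\begin{enumerate}
\item $K_{p,1}(X,L)=0$ if $(p+1)(s+1)\geq r+2$, and
\item $K_{p-1,2}(X,L)=0$ if $(p+1)(s+1)\leq r+2$.
\end{enumerate}
\end{MSC}

\noindent The case $p=1$ is the theorem on quadrics, and the case $s=1$ is Green's conjecture for a general curve, proved by Voisin \cite{Voisin02,Voisin05}. Our main result is a vanishing theorem in which $p$, $s$, and $\rho$ are all arbitrary.

\begin{theorem}\label{thm:main}
Let $L$ be a general line bundle of degree $d$ and rank $r$ on a general curve $X$ of genus $g$, and let $t=\lfloor d/r\rfloor$. Then
\[
K_{p,1}(X,L)=0\quad\text{for all } p\geq r/t.
\]
\end{theorem}

\noindent Consequently $\kappa_{p-1,2}=-\chi_p$ for $r/t\leq p\leq r$. Let $\ell$ be the length of the linear strand, that is, the largest $p$ with $K_{p,1}\neq0$, or zero if $X$ lies on no quadric.

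\begin{corollary}\label{cor:length}
For $X$ and $L$ as in Theorem~\ref{thm:main},
\[
\lfloor r^2/d\rfloor\ \leq\ \ell+1\ \leq\ \lceil r/t\rceil .
\]
In particular, if $r$ divides $d$ then $\ell+1$ is $r^2/d$ rounded up or down. If in addition $t$ divides $r$, or $t$ divides $r+1$ and $s\geq1$, then $\ell=\lceil r/t\rceil-1$.
\end{corollary}

When $\rho=0$ we have $d=tr$ with $t=s+1$. Part (1) of the conjecture asks for vanishing when $p\geq(r+1-s)/(s+1)$, and Theorem~\ref{thm:main} gives it when $p\geq r/(s+1)$. So part (1) holds in full, for every $s$, if $r\equiv0$ or $-1$ modulo $s+1$. For any other $r$, it holds with the possible exception of a single value of $p$. For $s=1$ the two residue classes cover all $r$, and we recover Voisin's theorem.

In the range of part (2), we show that the Betti numbers are close to their conjectured values.

\begin{theorem}\label{thm:betti}
Suppose $\rho=0$, $s\geq1$, and $X$ is general. Let $p\geq1$, and suppose that $j=\frac{r+2}{s+1}-(p+1)$ is nonnegative. Then
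\[
\kappa_{p-1,2}\ \leq\ \varepsilon_p:=\sum_{i\geq2}\binom si\binom{r+1}{p+1-i}.
\]
If $j>0$, then $\chi_p\leq\kappa_{p,1}\leq\left(1+\frac{3}{2j}\right)\chi_p$.
\end{theorem}

\begin{remark}
Larson extended the theorem on quadrics to hypersurfaces of all degrees \cite{Larson}. This determines the Hilbert function of $X$, but does not separate the two Betti numbers on a diagonal with $p\geq2$. The cases of the conjecture with $(p+1)(s+1)=r+2$ underlie the virtual Koszul divisors of Farkas. Besides the families $p=1$ and $s=1$, he records the cases $s=2$, $p\in\{2,3\}$, which were checked by computer \cite[\S1]{Farkas09}. For nonspecial line bundles, related results include the gonality theorem in large degree \cite{EL} and the generic secant conjecture \cite{FK}. These concern degrees up to about $2r$, whereas Theorem~\ref{thm:main} allows any ratio $d/r$.
\end{remark}

The proof is by specialization to the rational curve
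\[
u\longmapsto\left[\frac1{(u-y_0)^t}:\cdots:\frac1{(u-y_r)^t}\right].
\]
A residue computation identifies its linear syzygies with the sections of a vector bundle of rank $p$ on $\PP^{p+1}$, and we compute these sections from a short resolution.

\begin{remark}
Cuspidal rational curves were introduced into Brill--Noether theory by Eisenbud and Harris \cite{EH}. For $t=2$, our curve is a hyperplane section of the tangent developable of a rational normal curve. The argument is then a variant of the proof of the generic Green conjecture by Aprodu, Farkas, Papadima, Raicu, and Weyman \cite{AFPRW}, and the bundle is dual to one of those constructed by Tango \cite{Tango}. The idea of using Hermite reciprocity to turn the order of a syzygy into the dimension of an auxiliary space comes from \cite{AFPRW}; see also \cite{RS}. The new point is that cusps of higher multiplicity reach linear series of every speciality while keeping the equations on $\PP^{p+1}$ linear.
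\end{remark}

\begin{remark}
We do not prove the full conjecture. For $s\geq2$, part (2) and the one remaining group in part (1) are out of reach of this specialization, because the special curve attains both of our bounds (Remark~\ref{rem:sharp}). In particular, for $p=1$ the result of \cite{JP} is sharper than ours.
\end{remark}

\section{Preliminaries}\label{sec:prelim}

Since $\rho\geq0$, exactly one component of the space of nondegenerate maps of degree $d$ from smooth curves of genus $g$ to $\PP^r$ dominates the moduli of curves. Its general member is an embedding by a complete linear series whose Petri map
\[
V\otimes H^0(K_X\otimes L^{-1})\to H^0(K_X)
\]
is injective; see \cite[\S2]{Vogt} for these facts and their sources. From now on, $(X,L)$ is such a general member. By the basepoint free pencil trick, $L^j$ is nonspecial for $j\geq2$ \cite[\S2]{JP}.

\begin{notation}
Throughout, $p\geq1$, and we write $q=p+1$ and $m=t-1$. Since $\rho\geq0$, we have $0\leq s\leq m$.
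\end{notation}

We first recall why \eqref{eq:chi} holds.

\begin{lemma}\label{lem:euler}
For $1\leq p\leq r$,
\[
\kappa_{p,1}-\kappa_{p-1,2}=p\binom{r+1}{p+1}-d\binom{r-1}{p-1}+s\binom r{p-1}=\chi_p.
\]
\end{lemma}

\begin{proof}
By Green's duality theorem \cite[\S2.c]{Green}, $K_{i,j}(X,L)$ is dual to the homology at $\wedge^{r-1-i}V\otimes H^0(K_X\otimes L^{2-j})$ of the Koszul complex of $\bigoplus_kH^0(K_X\otimes L^k)$. This term is zero for $j\geq4$. For $j=3$ and $i=q-3$, the outgoing differential
\[
\wedge^{r+2-q}V\otimes H^0(K_X\otimes L^{-1})\to\wedge^{r+1-q}V\otimes H^0(K_X)
\]
is injective, by the Petri condition. Also $K_{q,0}=0$. So $K_{p,1}$ and $K_{p-1,2}$ are the only groups of total degree $q$ that can be nonzero.

By Riemann--Roch, $\sum_j h^0(L^j)z^j=h(z)/(1-z)^2$, where
\[
h(z)=1+(r-1)z+(d-r-s)z^2+sz^3.
\]
Hence $(-1)^p(\kappa_{p,1}-\kappa_{p-1,2})$ is the coefficient of $z^q$ in $h(z)(1-z)^{r-1}$. Expanding gives the formula.
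\end{proof}

Now regard $V$ as the space of linear forms on $\PP^r$, with basis $x_0,\ldots,x_r$. For a reduced nondegenerate curve $Z\subset\PP^r$, let $I_2(Z)$ be the space of quadrics containing it, and set
\[
K_{p,1}(Z)=\ker\left(\wedge^pV\otimes V\to\wedge^{p-1}V\otimes\frac{\Sym^2V}{I_2(Z)}\right)\Big/\wedge^{p+1}V.
\]
For $Z=X$ this is $K_{p,1}(X,L)$. The following form of semicontinuity does not require the number of quadrics to be constant.

\begin{lemma}\label{lem:semi}
Let $Y_b$ be a flat family of reduced projective curves over a smooth curve with a marked point $0$, and let $\nu_b\colon Y_b\to\PP^r$ be a family of maps with nondegenerate images $Z_b$. Then $\dim K_{p,1}(Z_b)\leq\dim K_{p,1}(Z_0)$ for general $b$.
\end{lemma}

\begin{proof}
Let $I$ be the limit of $I_2(Z_b)$ in the Grassmannian of subspaces of $\Sym^2V$. By flatness, every point of $Z_0$ is a limit of points of $Z_b$, so $I\subset I_2(Z_0)$. The dimension of the kernel of $\wedge^pV\otimes V\to\wedge^{p-1}V\otimes(\Sym^2V/I)$ is upper semicontinuous in $I$, and cannot decrease when $I$ is enlarged.
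\end{proof}

For $S\subset\{0,\ldots,r\}$, let $x_S$ be the wedge product of the $x_i$ with $i\in S$, in increasing order. Let $\iota_i$ denote contraction with the $i$th dual basis vector, so the Koszul differential is
\[
\partial(\alpha\otimes x_i)=\sum_j\iota_j\alpha\otimes x_ix_j.
\]

\begin{lemma}\label{lem:coords}
Suppose $Z$ contains the $r+1$ coordinate points. Then $K_{p,1}(Z)$ is the space of collections $\varphi=(\varphi_S)_{|S|=q}$, where $\varphi_S$ is a function $S\to\CC$ taken modulo constants, such that
\begin{equation}\label{eq:syzygy}
\sum_S\ \sum_{\substack{i,j\in S\\ i<j}}\big(\varphi_S(i)-\varphi_S(j)\big)\,\iota_j\iota_ix_S\otimes x_ix_j\ \in\ \wedge^{p-1}V\otimes I_2(Z).
\end{equation}
\end{lemma}

\begin{proof}
Suppose $\xi=\sum a_{R,i}\,x_R\otimes x_i$ satisfies $\partial\xi\in\wedge^{p-1}V\otimes I_2(Z)$. For $i\in R$, the coefficient of $\iota_ix_R\otimes x_i^2$ in $\partial\xi$ is $a_{R,i}$. It is zero, because no square occurs in a quadric through the coordinate points. Therefore
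\[
\xi=\sum_{|S|=q}\sum_{i\in S}\varphi_S(i)\,\iota_ix_S\otimes x_i
\]
for unique functions $\varphi_S$. Then $\partial\xi$ is the sum in \eqref{eq:syzygy}, and $\xi$ comes from $\wedge^qV$ exactly when every $\varphi_S$ is constant.
\end{proof}

\section{A rational curve with $r+1$ cusps}\label{sec:curve}

Let $f_0,\ldots,f_r\in\CC[u]$ be pairwise coprime monic polynomials of degree $t$, and define
\[
\nu_f\colon\PP^1\to\PP^r,\qquad u\mapsto[1/f_0(u):\cdots:1/f_r(u)].
\]
Clearing denominators shows that $\nu_f$ has degree $tr$. It is nondegenerate, and it sends the roots of $f_i$ to the $i$th coordinate point.

\begin{notation}
Fix distinct numbers $y_0,\ldots,y_r$. For the rest of the paper, $Z$ is the image of $\nu_f$ for $f_i=(u-y_i)^t$.
\end{notation}

\begin{proposition}\label{prop:specialize}
We have $\dim K_{p,1}(X,L)\leq\dim K_{p,1}(Z)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:semi}, it is enough to prove this with $Z$ replaced by the image of $\nu_f$ for general $f$. So assume that the $t(r+1)$ roots of the $f_i$ are distinct.

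Form a nodal curve $Y$ from $\PP^1$ by attaching, for each $i$, a smooth rational curve $E_i$ at the $t$ roots of $f_i$. Its arithmetic genus is $m(r+1)$. Extend $\nu_f$ to a map $\nu\colon Y\to\PP^r$ that contracts each $E_i$, and let $N=\nu^*\cO(1)$.

We claim that $H^1(\nu^*T_{\PP^r})=0$. By the Euler sequence and Serre duality, this is equivalent to the injectivity of
\begin{equation}\label{eq:petri}
V\otimes H^0(\omega_Y\otimes N^{-1})\to H^0(\omega_Y).
\end{equation}
Trivialize $N$ at the generic point of $\PP^1$ so that $x_i=1/f_i$. A section of $\omega_Y\otimes N^{-1}$ then restricts to a rational form $\sigma$ on $\PP^1$ such that every $\sigma/f_i$ has at most simple poles at the nodes, and no other poles. Thus $\sigma$ is regular on the affine line and has a pole of order at most $t$ at infinity. This means $\sigma=a(u)\,du$ with $\deg a\leq t-2$. The section is determined by $\sigma$, since $N$ is trivial on $E_i$ and a form on $E_i$ with simple poles is determined by its residues. An element of the kernel of \eqref{eq:petri} therefore gives a relation $\sum a_i/f_i=0$ with $\deg a_i\leq t-2$. Then $f_i$ divides $a_i$, so every $a_i$ is zero. This proves the claim.

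We now adjust the degree and genus. Attach $d-tr$ further rational curves, each meeting $\PP^1$ at two general points and mapping isomorphically to the line through their images. The restriction of $T_{\PP^r}$ to a line is $\cO(2)\oplus\cO(1)^{r-1}$, which has no $H^1$ after twisting down by two points. So $H^1(\nu^*T_{\PP^r})$ is still zero. The degree is now $d$, and the genus is
\[
m(r+1)+d-tr=g+(m-s).
\]
Next, normalize $m-s$ of the $m+1$ nodes on $E_0$. The resulting curve $Y'$ is connected of genus $g$. Passing to a partial normalization induces a surjection on $H^1$, so the map $\nu'\colon Y'\to\PP^r$ satisfies $H^1(\nu'^*T_{\PP^r})=0$.

It follows that the relative space of maps to $\PP^r$ is smooth over a versal deformation space of $Y'$ at the point $\nu'$. A neighborhood of $\nu'$ therefore dominates the moduli of curves. Since $\nu'$ is nondegenerate, it is a limit of general members of the component described in \S\ref{sec:prelim}. Lemma~\ref{lem:semi} gives
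\[
\dim K_{p,1}(X,L)\leq\dim K_{p,1}(\nu'(Y')).
\]
Finally, $K_{p,1}(\nu'(Y'))\subset K_{p,1}(\nu_f(\PP^1))$, because $\nu'(Y')$ contains $\nu_f(\PP^1)$.
\end{proof}

\section{A vector bundle on the space of polynomials}\label{sec:bundle}

Write $\CC[u]_{\leq k}$ for the space of polynomials of degree at most $k$. Let $\PP^q$ be the space of lines in $\CC[u]_{\leq q}$, and put
\[
A=\CC[u]_{\leq tq-2},\qquad B=\CC[u]_{\leq mq}.
\]
For a nonzero $P\in\CC[u]_{\leq q}$ and $b\in B$, define
\begin{equation}\label{eq:delta}
\delta_P(b)=b'P-mbP'=P^t\,\frac{d}{du}\!\left(\frac b{P^m}\right).
\end{equation}
The coefficient of $u^{tq-1}$ cancels, so $\delta_P(b)\in A$. The first expression is linear in $P$. The second shows that, for every nonzero $P$, the kernel of $\delta_P$ is spanned by $P^m$. We therefore have an exact sequence of vector bundles on $\PP^q$,
\begin{equation}\label{eq:E}
0\to\cO(-t)\xrightarrow{P^m}B\otimes\cO(-1)\xrightarrow{\ \delta\ }A\otimes\cO\to\cE\to0.
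\end{equation}
The bundle $\cE$ has rank $(tq-1)-mq=p$ and degree $(mq+1)-t=mp$. Hence
\begin{equation}\label{eq:dual}
\cE^\vee\cong(\wedge^{p-1}\cE)(-mp).
\end{equation}

\begin{proposition}\label{prop:cohomology}
Let $e$ be an integer.
\begin{enumerate}
\item The bundle $(\wedge^{p-1}\cE)(e)$ has a nonzero section if and only if $e\geq0$.
\item If $e\geq m-2$, then it has no higher cohomology.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cB\subset A\otimes\cO$ be the image of $\delta$, and let $k=p-1=q-2$. The Koszul complex of this subbundle is an exact sequence
\[
0\to\Sym^k\cB\to\cdots\to\wedge^{k-i}A\otimes\Sym^i\cB\to\cdots\to\wedge^kA\otimes\cO\to\wedge^k\cE\to0.
\]
Since $\cB$ is the quotient of $B\otimes\cO(-1)$ by the line subbundle $\cO(-m-1)$, we also have exact sequences
\begin{equation}\label{eq:sym}
0\to\Sym^{i-1}B\otimes\cO(-i-m)\to\Sym^iB\otimes\cO(-i)\to\Sym^i\cB\to0
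\end{equation}
for $i\geq1$.

Line bundles on $\PP^q$ have no cohomology in degrees $1,\ldots,q-1$. So \eqref{eq:sym} gives $H^i((\Sym^i\cB)(e))=0$ for $1\leq i\leq q-2$. Breaking the Koszul complex into short exact sequences, we find that
\[
\wedge^kA\otimes H^0(\cO(e))\to H^0((\wedge^k\cE)(e))
\]
is surjective. The target is therefore zero for $e<0$. It is nonzero for $e\geq0$, because $\wedge^k\cE$ is globally generated. This proves (1).

If $e\geq m-2$, then after twisting by $\cO(e)$, the line bundles in \eqref{eq:sym} with $i\leq k$ have degree at least $e-k-m\geq-q$. So does $\cO(e)$ itself. Such line bundles have no higher cohomology. The same is then true of each $(\Sym^i\cB)(e)$ with $0\leq i\leq k$, and hence of $(\wedge^k\cE)(e)$.
\end{proof}

At a polynomial with distinct roots, the fiber of $\cE^\vee$ is described by residues. For a subset $S\subset\{0,\ldots,r\}$, let $P_S=\prod_{i\in S}(u-y_i)$. If $|S|=q$, we associate to a function $\varphi_S\colon S\to\CC$ the functional $c_S\in A^\vee$ given by
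\begin{equation}\label{eq:cS}
c_S(a)=\sum_{i\in S}\varphi_S(i)\,\Res_{y_i}\frac{a\,du}{P_S^t}.
\end{equation}

\begin{lemma}\label{lem:fiber}
The map $\varphi_S\mapsto c_S$ is an isomorphism from the functions on $S$ modulo constants to the annihilator of $\delta_{P_S}(B)$ in $A^\vee$.
\end{lemma}

\begin{proof}
The form $a\,du/P_S^t$ is regular at infinity, so constant functions map to zero by the residue theorem. Taking $a=P_S^t/((u-y_i)(u-y_j))$ shows that $c_S=0$ forces $\varphi_S(i)=\varphi_S(j)$. If $a=\delta_{P_S}(b)$, then the form is exact by \eqref{eq:delta}, so $c_S(a)=0$. We thus have an injection between two spaces of dimension $p$.
\end{proof}

\section{Syzygies and residues}\label{sec:residues}

In this section we compute the linear strand of $Z$. We assume $p\leq r$, since otherwise $K_{p,1}(Z)=0$ by Lemma~\ref{lem:coords}. Given a collection $\varphi=(\varphi_S)$ as in that lemma, define $c_S$ by \eqref{eq:cS}, and let
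\[
c=\sum_{|S|=q}x_S\otimes c_S\ \in\ \wedge^qV\otimes A^\vee.
\]
Let $\iota=\iota_0+\cdots+\iota_r$, and let $V_0\subset V$ be the hyperplane on which $\iota$ vanishes. The kernel of $\iota$ on $\wedge^qV$ is $\wedge^qV_0$.

\begin{lemma}\label{lem:cycle}
The collection $\varphi$ lies in $K_{p,1}(Z)$ if and only if $c\in\wedge^qV_0\otimes A^\vee$.
\end{lemma}

\begin{proof}
Write $f_i=(u-y_i)^t$. For a subset $R$ of size $p$ and $j\notin R$, define a sign by $\iota_jx_{R\cup j}=\epsilon(j,R)\,x_R$. For $i\in R$, set
\[
\gamma_{R,i}=\sum_{j\notin R}\epsilon(j,R)\,\frac{\varphi_{R\cup j}(i)-\varphi_{R\cup j}(j)}{f_j}.
\]
This rational function is regular at $y_i$. We show that each condition in the lemma is equivalent to
\begin{equation}\label{eq:jets}
\gamma_{R,i}\text{ vanishes to order at least $t$ at $y_i$, for all $R$ and all $i\in R$.}
\end{equation}

First, substitute $1/f_i$ for $x_i$ in the second tensor factor of \eqref{eq:syzygy}. The result is a rational function $\Theta(u)$ with values in $\wedge^{p-1}V$, and $\varphi\in K_{p,1}(Z)$ if and only if $\Theta=0$. Since $\Theta$ vanishes at infinity, it is zero exactly when it is regular at every $y_i$. The summand in \eqref{eq:syzygy} is symmetric in $i$ and $j$, and $\iota_j\iota_i=-\iota_i\iota_j$. So the terms of $\Theta$ that involve $f_i$ add up to
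\[
-\frac1{f_i}\sum_{R\ni i}\gamma_{R,i}\,\iota_ix_R.
\]
The vectors $\iota_ix_R$ with $R\ni i$ are linearly independent. Thus $\Theta=0$ is equivalent to \eqref{eq:jets}.

Next, the coefficient of $x_R$ in $\iota c$ is $\sum_{j\notin R}\epsilon(j,R)\,c_{R\cup j}$. To evaluate $c_{R\cup j}$, we may subtract the constant $\varphi_{R\cup j}(j)$ from $\varphi_{R\cup j}$, which removes the residue at $y_j$ from \eqref{eq:cS}. Since $P_{R\cup j}^t=P_R^tf_j$, the coefficient of $x_R$ is the functional
\[
a\longmapsto\sum_{i\in R}\Res_{y_i}\frac{a\,\gamma_{R,i}\,du}{P_R^t}.
\]
It is zero if \eqref{eq:jets} holds. Conversely, $A$ surjects onto $\CC[u]/(P_R^t)$, because $tq-2\geq tp-1$. So the classes of $a$ modulo the $f_i$, for $i\in R$, can be prescribed independently. Since the residue pairing on $\CC[u]/(f_i)$ is perfect, the vanishing of these functionals implies \eqref{eq:jets}.
\end{proof}

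The next lemma is a form of Hermite reciprocity.

\begin{lemma}\label{lem:hermite}
There are nonzero constants $\lambda_S$ such that the map
\[
G\longmapsto\sum_{|S|=q}\lambda_S\,G(P_S)\,x_S
\]
gives isomorphisms $H^0(\PP^q,\cO(r-q+1))\cong\wedge^qV$ and $H^0(\PP^q,\cO(r-q))\cong\wedge^qV_0$.
\end{lemma}

\begin{proof}
Let $w_i=\prod_{j\neq i}(y_i-y_j)^{-1}$. The map $h\mapsto\sum w_ih(y_i)x_i$ is an isomorphism $\CC[u]_{\leq r}\to V$. By Lagrange interpolation, $\sum w_ih(y_i)$ is the coefficient of $u^r$ in $h$, so $\CC[u]_{\leq r-1}$ corresponds to $V_0$.

Sending $h_1\wedge\cdots\wedge h_q$ to $\det(h_a(z_b))$ identifies $\wedge^q\CC[u]_{\leq k}$ with the alternating polynomials in $z_1,\ldots,z_q$ of degree at most $k$ in each variable. Division by the Vandermonde determinant identifies these with the symmetric polynomials of degree at most $k-q+1$ in each variable. The latter are the polynomials of total degree at most $k-q+1$ in the elementary symmetric functions. Equivalently, they are the forms of degree $k-q+1$ on $\CC[u]_{\leq q}$, evaluated at $\prod(u-z_b)$.

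Now take $k=r$ and $k=r-1$. The lemma follows, with $\lambda_S$ equal to $\prod_{i\in S}w_i$ times the Vandermonde determinant of $(y_i)_{i\in S}$.
\end{proof}

\begin{theorem}\label{thm:Z}
For $1\leq p\leq r$,
\[
K_{p,1}(Z)\ \cong\ H^0\big(\PP^q,\cE^\vee(r-q)\big)\ \cong\ H^0\big(\PP^q,(\wedge^{p-1}\cE)(r-1-tp)\big).
\]
\end{theorem}

\begin{proof}
By Lemmas~\ref{lem:fiber} and~\ref{lem:cycle}, $K_{p,1}(Z)$ is the space of elements $c\in\wedge^qV_0\otimes A^\vee$ such that each $c_S$ annihilates $\delta_{P_S}(B)$. By Lemma~\ref{lem:hermite}, it is therefore the space of $A^\vee$-valued forms $G$ of degree $r-q$ on $\PP^q$ such that, for every $b\in B$, the function
\[
P\longmapsto\langle G(P),\delta_P(b)\rangle
\]
vanishes at all of the points $P_S$.

Since $\delta_P$ is linear in $P$, this function is a form of degree $r-q+1$. By the first isomorphism in Lemma~\ref{lem:hermite}, it vanishes at every $P_S$ only if it is identically zero. So $K_{p,1}(Z)$ is the kernel of
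\[
\delta^\vee\colon A^\vee\otimes H^0(\cO(r-q))\to B^\vee\otimes H^0(\cO(r-q+1)).
\]
By the dual of \eqref{eq:E}, this kernel is $H^0(\cE^\vee(r-q))$. The second isomorphism follows from \eqref{eq:dual}, since $r-q-mp=r-1-tp$.
\end{proof}

\begin{example}
Take $t=2$ and $p=2$. Then $\dim A=5$ and $\dim B=4$. For $r=4,5,6$, the sequence \eqref{eq:E} gives $h^0(\cE(r-5))=0,5,16$. These are the numbers of linear syzygies among the quadrics containing a general canonical curve of genus $5$, $6$, and $7$.
\end{example}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:specialize}, it suffices to show that $K_{p,1}(Z)=0$, and we may assume $p\leq r$. If $p\geq r/t$, then $r-1-tp<0$. The vanishing follows from Theorem~\ref{thm:Z} and Proposition~\ref{prop:cohomology}(1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:length}]
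The upper bound is Theorem~\ref{thm:main}. If $2\leq p+1\leq r^2/d$, then $(r+1)/(p+1)>d/r$. So $\chi_p>0$, and $K_{p,1}\neq0$ by Lemma~\ref{lem:euler}. This gives the lower bound.

Now suppose $d=tr$, so that $r^2/d=r/t$. If $t$ divides $r$, the two bounds agree. If $t$ divides $r+1$ and $s\geq1$, then $t\geq2$, and we put $p=(r+1)/t-1=\lceil r/t\rceil-1$. Either $p=0$ and there is nothing to prove, or \eqref{eq:chi} gives $\chi_p=s\binom r{p-1}>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:betti}]
Here $m=s$ and $d=tr$. The hypothesis $tq\leq r+2$ says that $r-1-tp\geq m-2$. By Theorem~\ref{thm:Z} and Proposition~\ref{prop:cohomology}(2), the dimension of $K_{p,1}(Z)$ is the Euler characteristic of $\cE^\vee(r-q)$. The dual of \eqref{eq:E} then gives
\[
\dim K_{p,1}(Z)=(tq-1)\binom rq-(sq+1)\binom{r+1}q+\binom{r+1+s}q.
\]
By Vandermonde's identity, the last term is $\binom{r+1}q+s\binom{r+1}p+\varepsilon_p$. Applying Pascal's rule and Lemma~\ref{lem:euler}, we obtain
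\begin{equation}\label{eq:exact}
\dim K_{p,1}(Z)=p\binom{r+1}q-tp\binom rp+s\binom r{p-1}+\varepsilon_p=\chi_p+\varepsilon_p.
\end{equation}
Proposition~\ref{prop:specialize} now gives $0\leq\kappa_{p-1,2}=\kappa_{p,1}-\chi_p\leq\varepsilon_p$.

It remains to compare $\varepsilon_p$ with $\chi_p$. Note that $r-p\geq qs-1$. The number $\varepsilon_p$ counts the subsets of size $q$ in a set of size $r+1+s$ that contain at least two of $s$ marked elements. Hence
\[
\varepsilon_p\leq\binom s2\binom{r+s-1}{p-1}\leq\binom s2\left(1+\frac{p-1}{r-p+2}\right)^{s-1}\binom r{p-1}.
\]
The middle factor is at most $(1+1/s)^{s-1}<3$. On the other hand, for $\rho=0$ the formula \eqref{eq:chi} factors as
\[
\chi_p=\binom r{p-1}\frac{(r-p)(r+2-tq)}q\ \geq\ \binom r{p-1}(s-1)\,tj.
\]
Therefore $\varepsilon_p\leq\frac3{2j}\chi_p$ when $j>0$, as required.
\end{proof}

\begin{example}
Let $X$ be general of genus $60$, and let $L$ be residual to a pencil of minimal degree $31$. Then $s=2$, $r=29$, and $d=87$. By Corollary~\ref{cor:length}, $K_{p,1}(X,L)$ is nonzero exactly for $1\leq p\leq9$, as the conjecture predicts, and $\kappa_{p-1,2}=-\chi_p$ for $10\leq p\leq29$.
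\end{example}

\begin{remark}\label{rem:sharp}
Neither bound can be improved for the curve $Z$. Proposition~\ref{prop:cohomology}(1) shows that $K_{p,1}(Z)\neq0$ for all $1\leq p<r/t$, and \eqref{eq:exact} is an equality. The discrepancy already appears for quadrics: when $\rho=0$ and $r\geq2s$, the curve $Z$ lies on $\varepsilon_1=\binom s2$ more independent quadrics than $X$ does. This parallels the failure of maximal rank for curves on $K3$ surfaces found by Voisin \cite{Voisin92}. Part (2) of the conjecture amounts to the statement that $\varepsilon_p$ dimensions of $K_{p,1}(Z)$ are lost under a general smoothing, which we have not been able to prove.
\end{remark}

\end{document}
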